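\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rk}{rank}
\newcommand\PP{{\mathbb P}}
\newcommand\ZZ{{\mathbb Z}}
\newcommand\HH{{\mathbb H}}
\newcommand\sB{{\mathcal B}}
\newcommand\sC{{\mathcal C}}
\newcommand\sE{{\mathcal E}}
\newcommand\sG{{\mathcal G}}
\newcommand\sL{{\mathcal L}}
\newcommand\sO{{\mathcal O}}

\begin{document}
\title{Exponential Bounds for ACM Bundles on Hypersurfaces\\ of Arbitrary Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
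We bound from below the size of a non-split ACM bundle $\sE$ on a smooth hypersurface of dimension
$n$ and degree $d$, over any field. If the presentation matrix of $\sE$ has entries of degree at
least $a$, then $\sE$ has rank at least $n^{-4}e^{na/10d}$. If the degrees of the generators of $\sE$
lie in $s$ residue classes modulo $d$, then there are at least $n^{-4s-2}e^{n/10s}$ generators. For
bounded $d/a$ or bounded $s$, this gives the exponential growth predicted by Buchweitz, Greuel and
Schreyer, uniformly in $d$, with a smaller base than the conjectured one. No stability or regularity
condition is imposed on $\sE$.
\end{abstract}

\section*{Introduction}

Horrocks (\cite{Ho}) attached to each vector bundle on projective space a complex of free modules
with homology of finite length, and deduced that a bundle without intermediate cohomology is a sum of
line bundles. On a smooth hypersurface $X\subset\PP^{n+1}$ of degree $d\geq 2$ this criterion fails.
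The bundles without intermediate cohomology are called ACM, and we call one split if it has the form
$\oplus_i\sO_X(a_i)$. Malaspina and Rao (\cite{M-R}) extended the Horrocks correspondence to ACM
varieties, and in their description the ACM bundles are the objects against which all other bundles
are tested. On a quadric, Kn\"orrer (\cite{Kn}) showed that they are built from line bundles and
spinor bundles. In higher degree it is not even known how small they can be.

Buchweitz, Greuel and Schreyer (\cite{B-G-S}) conjectured that the spinor bundles are the smallest: a
non-split ACM bundle $\sE$ on $X$ should have rank at least $2^{\lfloor (n-1)/2\rfloor}$, and
$H^0_*(\sE)$ should need at least $2^{\lfloor (n+1)/2\rfloor}$ generators. Rank two was settled by
Kleppe (\cite{Kl}, see also \cite{M-R-R}) and rank three by Tripathi (\cite{Tr}). Erman (\cite{Er})
treated certain generic polynomials. The general lower bounds that we know in the literature are at
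most linear in $n$: about $n/2$ by Bruns (\cite{Br}), and about $n$ for Ulrich bundles by Lopez,
Raychaudhury and Takahashi (\cite{L-R-T}), improving on \cite{B-E-S}. For free resolutions there is
the exponential bound of Walker (\cite{Wa}). It fails for longer complexes (\cite{I-W}), except in
characteristic two (\cite{Va}). These results do not cover the periodic complexes which arise from
ACM bundles.

In this paper we prove two exponential bounds which do not deteriorate when all degrees are
multiplied by a common factor. Let $\sE$ be a non-split ACM bundle on $X$, with $n\geq 2$.
\begin{itemize}
\item If the non-zero entries of the minimal presentation matrix of $H^0_*(\sE)$ have degree at
least $a$, then $\rk\sE\geq n^{-4}\exp\left(\frac{na}{10d}\right)$ (Theorem \ref{relations}).
\item If the degrees of the minimal generators of $H^0_*(\sE)$ lie in at most $s$ residue classes
modulo $d$, then there are at least $n^{-4s-2}\exp\left(\frac{n}{10s}\right)$ of them (Theorem
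\ref{classes}).
\end{itemize}
The degrees of the generators may be spread over an interval of any length. These theorems fall short
of the conjecture in two ways. The base of the exponential is less than $\sqrt2$. Also, although the
first hypothesis always holds with $a=1$, the resulting bound says nothing once $d$ is comparable to
$n$.

In Section 1 we form the complex of endomorphisms of the matrix factorization of $\sE$, which is a
periodic analogue of a Horrocks complex. We follow the identity endomorphism through the filtration
of this complex by degree, and a Chebyshev polynomial turns the outcome into a bound (Theorem
\ref{main}). Several of the tools are borrowed. Testing a free complex against line bundles on a
product of projective lines is the method of Eisenbud and Schreyer (\cite{E-S}), developed by
Eisenbud and Erman (\cite{E-E}). Frobenius was used to carry such arguments to arbitrary varieties by
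Iyengar, Ma and Walker (\cite{I-M-W}). The polynomial estimate is of the kind studied by Coppersmith
and Rivlin (\cite{C-R}).

In Section 2 we apply this to bundles without relations of small degree, working on $X$ itself.

In the last section we treat bundles with few degrees modulo $d$, where we must first pass to a
subvariety. We end with examples which show the range and the limits of both theorems.

\section{The endomorphism complex of an ACM bundle}

Let $S=k[x_0,\dots,x_{n+1}]$ with $n\geq 2$, and let $X\subset\PP^{n+1}$ be a smooth hypersurface
with equation $f$ of degree $d\geq2$. Our statements are unchanged by field extension, so we take $k$
algebraically closed. Smoothness means that the ideal
$J=(f,\partial f/\partial x_0,\dots,\partial f/\partial x_{n+1})$ has no zeros in $\PP^{n+1}$.

Let $\sE\neq0$ be an ACM bundle of rank $r$ with no summand $\sO_X(t)$. By \cite{Ei}, $H^0_*(\sE)$ is
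the cokernel of $\varphi$ in a reduced matrix factorization
$$F_0(-d)\xrightarrow{\psi}F_1\xrightarrow{\varphi}F_0 .$$
This means that $F_0,F_1$ are graded free $S$-modules of the same rank $m\geq1$, that
$\varphi\psi=\psi\varphi=f\cdot I$, and that all non-zero entries have positive degree. The size $m$
is the number of minimal generators of $H^0_*(\sE)$, and $\det\varphi$ is a non-zero scalar multiple
of $f^r$.

Define $F_i$ for $i\in\ZZ$ by $F_{i+2}=F_i(-d)$, put $F=\oplus_iF_i$, and let $D:F_i\to F_{i-1}$ be
$\varphi$ or $\psi$ according as $i$ is odd or even. Let $\sigma:F_i\to F_{i+2}$ be the identity of
the underlying modules. It has degree $d$, it commutes with $D$, and $\sigma D^2=f$. We fix
homogeneous bases of the $F_i$ which correspond under $\sigma$, and write $|v|$ for the degree of a
basis element $v$.

\begin{definition}
Consider a sequence of degree zero maps between graded free modules with homogeneous bases. A
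\emph{path} of length $j\geq0$ is a sequence $v_0,\dots,v_j$ of basis elements in which $v_{i+1}$ has
non-zero coefficient in the image of $v_i$. Its \emph{degree} is $|v_0|-|v_j|$, which is the sum of
the degrees of these coefficients.
\end{definition}

Let $C_j$ be the module of $S$-linear maps $F\to F$ which send each $F_i$ to $F_{i+j}$ and commute
with $\sigma$. Thus $C_j=\Hom(F_0,F_j)\oplus\Hom(F_1,F_{j+1})$ is free of rank $2m^2$. Its basis
consists of the matrix units $v\mapsto v'$, of degree $|v'|-|v|$. For $g\in C_j$ put
$$\partial g=Dg-(-1)^jgD .$$
Then $\partial^2=0$, and $\partial$ satisfies the graded Leibniz rule for composition. The identity
$1\in C_0$ is a cycle. We write $C^{\leq t}$ (resp.\ $C^{<t}$) for the subcomplex spanned by the
basis elements of degree $\leq t$ (resp.\ $<t$), and we use the same notation for $F$. Note that
$C^{\leq t}\cdot C^{\leq t'}\subseteq C^{\leq t+t'}$.

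\begin{lemma}\label{basic}
\begin{enumerate}
\item A path of length $j$ in $C$ determines two paths in $F$ whose lengths add up to $j$ and whose
degrees add up to its degree.
\item For each form $g\in J$ of degree $d$, there is a homogeneous $h\in C_1$ of degree $d$ with
$\partial h=g\cdot1$.
\end{enumerate}
\end{lemma}
\begin{proof}
One step from the matrix unit $v\mapsto v'$ either moves $v'$ forwards along a non-zero entry of $D$,
or moves $v$ backwards along one. This gives the first part.

Differentiating the matrix identity $\sigma D^2=f$ shows that $\sigma\cdot\partial D/\partial x_i$,
an element of $C_1$ of degree $d-1$, has boundary $(\partial f/\partial x_i)\cdot 1$. The map which is
$\sigma D$ on the even terms of $F$ and zero on the odd terms has degree $d$ and boundary $f\cdot1$.
The second part follows by taking linear combinations.
\end{proof}

In particular $C$ has homology of finite length. Let $\sC$ be its sheafification, in which a basis
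element $v$ contributes a summand $\sO(-|v|)$. The identity is a global section of $\sC_0^{\leq0}$.

For a complex $\sB$ of coherent sheaves on a projective variety, $\HH_i(\sB)$ denotes
hypercohomology in homological degree $i$. It is computed by the total \v Cech complex of a finite
affine cover.

\begin{lemma}\label{spectral}
\begin{enumerate}
\item $\dim\HH_i(\sB)\leq\sum_jh^{j-i}(\sB_j)$.
\item If $\sB_j=0$ for $j<0$, the kernel of $H^0(\sB_0)/\partial H^0(\sB_1)\to\HH_0(\sB)$ has
dimension at most $\sum_{j\geq2}h^{j-1}(\sB_j)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Use the spectral sequence with $E_1^{-j,i}=H^i(\sB_j)$. In the second part, the given quotient is
$E_2^{0,0}$. No differential leaves it, and the one which arrives on page $j$ starts from a
subquotient of $H^{j-1}(\sB_j)$.
\end{proof}

For the rest of this section, $W\subseteq\PP^{n+1}$ is an integral subvariety of dimension
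$\nu\geq1$, and $\ell=(\nu+1)d$. We first see that the identity has disappeared by degree $\ell$.

\begin{lemma}\label{dies}
There is an affine cover of $W$ for which $1$ is a boundary in the total \v Cech complex of
$\sC^{\leq\ell}|_W$.
\end{lemma}
\begin{proof}
Choose forms $g_0,\dots,g_\nu\in J$ of degree $d$ without common zeros on $W$, and let $U_i$ be the
open set $g_i\neq0$. Dividing the element of Lemma \ref{basic} by $g_i$, we get a section $h_i$ of
$\sC_1^{\leq d}$ over $U_i$ with $\partial h_i=1$. For $0\leq j\leq \nu$, define a \v Cech
$j$-cochain with values in $\sC_{j+1}^{\leq(j+1)d}$ by
$$c^j_{i_0<\dots<i_j}=h_{i_0}h_{i_1}\cdots h_{i_j}.$$
If $\delta$ is the \v Cech differential, the Leibniz rule gives $\partial c^0=1$ and
$\partial c^j=\delta c^{j-1}$. Also $\delta c^\nu=0$, as there are only $\nu+1$ open sets. So for
suitable signs, the total differential of $\sum_j\pm c^j$ is $1$.
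\end{proof}

Now suppose that $k$ has characteristic $p>0$. Take a finite linear projection $W\to\PP^\nu$ and the
finite map $(\PP^1)^\nu\to\PP^\nu$ given by multiplying binary linear forms. Let $W'$ be a
$\nu$-dimensional irreducible component of the fibre product, with its reduced structure. It is
finite and surjective over $W$ and over $(\PP^1)^\nu$. Let $\gamma$ be its degree over the latter.
For $z\in\ZZ^\nu$, let $\sL(z)$ be the pullback of $\sO(z_1,\dots,z_\nu)$ to $W'$. Then $\sO_W(1)$
pulls back to $\sL(1,\dots,1)$.

\begin{lemma}\label{asymptotic}
Let $z\in\ZZ[1/p]^\nu$, and let $q$ run through the large powers of $p$.
\begin{enumerate}
\item If $i$ is the number of negative entries of $z$, then
$h^i(\sL(qz))=\gamma q^\nu|z_1\cdots z_\nu|+O(q^{\nu-1})$. For every other $i$, we have
$h^i(\sL(qz))=O(q^{\nu-1})$.
\item If some entry of $z$ is negative, then $H^0(\sL(qz))=0$.
\end{enumerate}
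\end{lemma}
\begin{proof}
For some $c$, the direct image of $\sO_{W'}$ on $(\PP^1)^\nu$ contains
$\sO(-c,\dots,-c)^{\oplus\gamma}$ with a quotient supported in dimension less than $\nu$. The twists
of this quotient by $\sO(qz)$ have cohomology of dimension $O(q^{\nu-1})$ (\cite{La}, Example 1.2.33,
whose proof works in any characteristic). The K\"unneth formula now gives the first part.

If $z_i<0$, then $\sL(qz)$ has negative degree on each curve lying over a line of the $i$-th ruling.
These curves cover $W'$, which gives the second part.
\end{proof}

The next definition lists the conditions under which the identity survives for a long time. At the
generic point of $W$ we trivialize $\sO(1)$, so that $D$ becomes a matrix over the field $k(W)$.

\begin{definition}\label{adapted}
Let $u$ be a real number with $0<u\leq d$, and let $b$ be an integer with $0\leq b<\nu$. We say that
$(W,u,b)$ is \emph{adapted} to the matrix factorization if
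\begin{enumerate}
\item every path of length $j$ in $C$ has degree at least $(j-b)u$;
\item there is no equation $1=Dh+hD+g$ with $h\in C_1^{<u}\otimes k(W)$ and
$g\in C_0^{<0}\otimes k(W)$.
\end{enumerate}
\end{definition}

In the second condition, $h$ sends each basis element $v$ of $F$ to a combination of basis elements
of degree less than $|v|+u$, and $g$ sends it to a combination of basis elements of degree less than
$|v|$. We say that $h$ raises degrees by less than $u$, and that $g$ lowers degrees.

\begin{proposition}\label{inequality}
Let $k$ have characteristic $p>0$ and let $(W,u,b)$ be adapted. Let $0\leq T\leq\ell$, let
$0<z_1\leq\dots\leq z_\nu$ be elements of $\ZZ[1/p]$ with $z_1<u$, and put $z_{\nu+1}=\infty$. Suppose
that
\begin{equation}\label{avoid}
(z_{j-1},z_j)\cap[(j-b)u,\,T]=\emptyset\qquad\text{for }2\leq j\leq\nu+1 .
\end{equation}
Then
$$z_1\cdots z_\nu\ \leq\ 2(\nu+1)m^2\max_{T\leq t\leq\ell}\ \prod_{i=1}^\nu|t-z_i| .$$
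\end{proposition}
\begin{proof}
For a complex $B$ of graded free $S$-modules, let $B[q]$ be the result of pulling its sheafification
back to $W'$, pulling back again by the $q$-th power Frobenius, and tensoring with $\sL(qz)$. A basis
element of degree $t$ contributes the line bundle $\sL(q(z_1-t),\dots,q(z_\nu-t))$. For $t\geq0$, the
rule $\xi\mapsto\xi\cdot1$ defines a map
$$\iota_t:H^0(\sL(qz))\to\HH_0(C^{\leq t}[q]).$$
We will bound the kernel and the image of $\iota_T$.

Consider the basis elements of $C^{\leq T}$ from which no path leads to a basis element of $C_0$ of
degree $\geq0$. They span a subcomplex. Let $B$ be the quotient. Then $B_j=0$ for $j<0$, and
$B_0=C_0^{\leq T}/C_0^{<0}$. By the first condition of Definition \ref{adapted}, the basis elements of
$B_j$ have degrees in $[(j-b)u,T]$. By Lemma \ref{asymptotic}, an element of degree $t$ contributes
only $O(q^{\nu-1})$ to $h^{j-1}(B_j[q])$ unless $z_{j-1}<t<z_j$. So (\ref{avoid}) gives
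$$\sum_{j\geq2}h^{j-1}(B_j[q])=O(q^{\nu-1}).$$
Suppose that $\xi\neq0$ and that $\xi\cdot1=\partial\eta$ in $B[q]$, with $\eta\in H^0(B_1[q])$. By the
second part of Lemma \ref{asymptotic}, $\eta$ involves only basis elements of degree $\leq z_1<u$. Now
divide by $\xi$ at the generic point of $W'$. We find that the linear system in the second condition
of Definition \ref{adapted} is solvable after the field extension $k(W)\to k(W')$, $x\mapsto x^q$. It
is then solvable over $k(W)$, a contradiction. Hence $H^0(\sL(qz))$ injects into
$H^0(B_0[q])/\partial H^0(B_1[q])$. By Lemma \ref{spectral}, its map to $\HH_0(B[q])$ has a kernel of
dimension $O(q^{\nu-1})$. This map factors through $\iota_T$, so
$$\dim\ker\iota_T=O(q^{\nu-1}).$$

Pulling back the cochain of Lemma \ref{dies} and multiplying it by $\xi$, we see that $\iota_\ell=0$.
So the image of $\iota_T$ lies in the image of $\HH_1((C^{\leq\ell}/C^{\leq T})[q])$. In the bound of
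Lemma \ref{spectral} for this group, only the terms with $1\leq j\leq\nu+1$ occur. Each has at most
$2m^2$ basis elements, with degrees in $(T,\ell]$. Therefore
$$\dim\operatorname{im}\iota_T\ \leq\ 2(\nu+1)m^2\,\gamma q^\nu\max_{T\leq t\leq\ell}\prod_i|t-z_i|
+O(q^{\nu-1}).$$
The source of $\iota_T$ has dimension $\gamma q^\nu z_1\cdots z_\nu+O(q^{\nu-1})$. Divide by
$\gamma q^\nu$ and let $q$ tend to infinity.
\end{proof}

It remains to choose the $z_i$. We start from the zeros of a Chebyshev polynomial, and move the first
few as far to the right as (\ref{avoid}) allows.

\begin{theorem}{\bf(the basic bound)}\label{main}
Let $k$ have characteristic $p>0$, and let $(W,u,b)$ be adapted to a reduced matrix factorization of
$f$ of size $m$. Put
$$L=\frac{(\nu+1)d}{u},\qquad K=\frac{4(\nu-b)^2}{\pi^2L}.$$
If $K\geq1$, then
$$m^2\ \geq\ \frac{e^{K-2}}{2(\nu+1)L^b\sqrt K}.$$
\end{theorem}
\begin{proof}
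Let $\mu=\nu-b$ and $\kappa=\lfloor K\rfloor$. Since $L\geq\nu+1$, we have $1\leq\kappa\leq\mu\leq L$.
The Chebyshev polynomial of degree $\mu$ for the interval $[0,L]$ has zeros
$$y_j=L\sin^2\frac{(2j-1)\pi}{4\mu}\ \leq\ \frac{j^2}{K},\qquad 1\leq j\leq\mu .$$
Its absolute value on $[0,L]$ is largest at $0$, so $\prod_j|t-y_j|\leq\prod_jy_j$ on this interval.

Put $w_j=\max\{y_j,\min\{j,\kappa\}\}$. This is a non-decreasing sequence, with $w_j=j$ for
$j\leq\kappa$ and $w_j\geq\kappa$ for $j\geq\kappa$. For each $j$, either $w_j=y_j$ or
$y_j\leq w_j\leq\kappa$. So $|t-w_j|\leq|t-y_j|$ when $t\geq\kappa$, and
\begin{equation}\label{cheb}
\max_{\kappa\leq t\leq L}|t-1|^b\prod_j|t-w_j|\ \leq\ L^b\prod_jy_j,\qquad\qquad
\prod_j\frac{w_j}{y_j}\ \geq\ \frac{K^\kappa}{\kappa!}.
\end{equation}

Take $T=\kappa u$ and $z=(u,\dots,u,uw_1,\dots,uw_\mu)$, with $b$ copies of $u$ at the start. Then
(\ref{avoid}) holds. Indeed, $z_{j-1}=z_j$ for $2\leq j\leq b+1$, while $z_j\leq(j-b)u$ for
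$b+2\leq j\leq b+\kappa$, and $z_{j-1}\geq T$ for $j>b+\kappa$.

Replace $T$ and each $z_j$ by the largest multiple of $p^{-c}$ strictly below it. The three
properties just listed persist, and now $0<z_1<u$ for large $c$. So Proposition \ref{inequality}
applies. Letting $c$ tend to infinity, we obtain its conclusion for the original $T$ and $z$. With
(\ref{cheb}), this reads
$$\frac{K^\kappa}{\kappa!}\leq2(\nu+1)m^2L^b .$$
Since $\kappa!\leq e\sqrt\kappa\,(\kappa/e)^\kappa$, the left side is at least $e^{K-2}/\sqrt K$.
\end{proof}

\begin{remark}\label{reduction}\
\begin{enumerate}
\item The assumption on the characteristic will cost us nothing. Given a reduced matrix
factorization in characteristic zero, write a power of each $x_i$ as a combination of the generators
of $J$. The coefficients of these expressions and of $f,\varphi,\psi$ lie in a finitely generated
subring of $k$. Reduce modulo a maximal ideal of this subring. We get a smooth hypersurface and a
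reduced matrix factorization in positive characteristic, with the same size and the same degrees of
basis elements. Zero entries remain zero.
\item A summand $\sO_X(t)$ of an ACM bundle adds one generator and a block $(f)$ to the presentation
matrix. Removing such summands preserves the hypotheses of the theorems below, and can only lower the
rank and the number of generators. So we will assume that there are none.
\end{enumerate}
\end{remark}

\section{Bundles without relations of small degree}

We now suppose that one of the two matrices has no entries of small degree. Nothing is asked of the
other one.

\begin{lemma}\label{adapted-X}
Let $n\geq3$. Suppose that all non-zero entries of $\varphi$, or all non-zero entries of $\psi$, have
degree at least $a\geq 1$. Then $a<d$, and $(X,a/2,2)$ is adapted.
\end{lemma}
\begin{proof}
The form $f$ is a sum of products of an entry of $\varphi$ and an entry of $\psi$. These have positive
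degrees, so $a<d$.

A path of length $j$ in $F$ uses the two matrices alternately, so it has degree at least $(j-1)a/2$.
By Lemma \ref{basic}, a path of length $j$ in $C$ has degree at least $(j-2)a/2$.

Suppose that the second condition of Definition \ref{adapted} fails. On $F_0\otimes k(X)$ we then have
$1=\varphi h+h\psi+g$, where $h$ raises degrees by less than $a/2$ and $g$ lowers degrees. If the
hypothesis is on $\varphi$, then $\varphi h+g$ lowers degrees and is therefore nilpotent. So $h\psi$
is invertible, and the square matrix $\psi$ is invertible over $k(X)$. As $\varphi\psi=0$ on $X$, we
get $\varphi=f\varphi'$ for a matrix $\varphi'$ over $S$. Then $\varphi'\psi=I$, which is impossible
because the entries of $\psi$ have positive degree. If the hypothesis is on $\psi$, the same argument
shows that $\varphi$ is invertible over $k(X)$, with the same contradiction.
\end{proof}

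\begin{theorem}{\bf(relations of large degree)}\label{relations}
Let $X$ be a smooth hypersurface of dimension $n\geq2$ and degree $d$, over any field.
\begin{enumerate}
\item Suppose that in a reduced matrix factorization of $f$, the non-zero entries of one of the two
matrices all have degree at least $a\geq1$. Then its size satisfies
$$m\geq n^{-3}\exp\left(\frac{na}{10d}\right).$$
\item Let $\sE$ be a non-split ACM bundle on $X$. If the non-zero entries of the minimal presentation
matrix of $H^0_*(\sE)$ over $S$ have degree at least $a\geq 1$, then
$$\rk\sE\geq n^{-4}\exp\left(\frac{na}{10d}\right).$$
\end{enumerate}
\end{theorem}
\begin{proof}
Put $\rho=d/a$. If $n<10\rho$, both bounds are less than $1$. So assume $n\geq10\rho$. Since $a<d$, we
have $n>10$. By Remark \ref{reduction} we may prove the first part in positive characteristic. Apply
Theorem \ref{main} to $(X,a/2,2)$. Here
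$$L=2(n+1)\rho\leq\frac{n^2}4,\qquad
n\ \geq\ K=\frac{2(n-2)^2}{\pi^2(n+1)\rho}\ \geq\ \frac{n-5}{5\rho}\ \geq\ \frac n{5\rho}-1\ \geq\ 1 .$$
Since $e^3(n+1)\leq8n^{3/2}$ for $n\geq10$, we get
$$m^2\ \geq\ \frac{8\,e^{n/5\rho}}{e^3(n+1)n^{9/2}}\ \geq\ n^{-6}e^{n/5\rho}.$$

For the second part, $\det\varphi$ is a non-zero form of degree $rd$, and each non-zero term in its
expansion has degree at least $ma$. Hence $r\geq m/\rho\geq m/n$.
\end{proof}

\begin{corollary}
Let $\sE_i$ be non-split ACM bundles on smooth hypersurfaces of dimensions $n_i\to\infty$ and degrees
$d_i$. If $\log\rk\sE_i=o(n_i)$, then the presentation matrix of $\sE_i$ has a non-zero entry of
degree $o(d_i)$. In particular $d_i\to\infty$.
\end{corollary}
\begin{proof}
Apply the theorem with $a$ equal to the least degree of a non-zero entry.
\end{proof}

\section{Bundles with few degrees modulo $d$}

In this section both matrices may have entries of small degree, and the second condition of
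Definition \ref{adapted} may fail on $X$. We will find a subvariety of small codimension on which it
holds. The following lemma is a graded case of the class inequality of Avramov, Buchweitz and Iyengar
(\cite{A-B-I}). It has a short proof in our setting.

\begin{lemma}\label{class}
Let $G\neq0$ be a bounded complex of finitely generated graded free $S$-modules whose non-zero
entries have positive degree. Suppose that every path in $G$ has length at most $l$, where
$1\leq l\leq n+1$. Then the closed set of points of $\PP^{n+1}$ at which the fibre of $G$ is not exact
has dimension at least $n+1-l$.
\end{lemma}
\begin{proof}
It suffices to show that this set meets every linear subspace $\Lambda$ of dimension $l$. A basis
element $v$ of least degree is a cycle. After a shift and a twist, assume that $v\in G_0$ and $|v|=0$.
Let $B$ be the quotient of $G$ by the span of the basis elements from which no path leads to $v$.
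Write $\sG$ and $\sB$ for the associated complexes on $\Lambda$.

We have $\sB_j=0$ unless $0\leq j\leq l$. Moreover $\sB_0=\sO_\Lambda$, and $\sB_1$ is a sum of
negative line bundles. Hence $H^{j-1}(\sB_j)=0$ for all $j\geq1$. By Lemma \ref{spectral}, the class
of $v$ is non-zero in $\HH_0(\sB)$, and so also in $\HH_0(\sG)$. Therefore some fibre of $\sG$ is not
exact.
\end{proof}

\begin{lemma}\label{adapted-W}
Suppose that the degrees of the basis elements of $F_0$ lie in at most $s$ residue classes modulo $d$,
and that $n\geq6s$. Then there is an integral subvariety $W\subset\PP^{n+1}$ of dimension $n+1-2s$
such that $(W,d/2s,4s)$ is adapted.
\end{lemma}
\begin{proof}
Put $u=d/2s$. Call a basis element of $F_i$ even or odd according to the parity of $i$. The degrees of
all even elements lie in the given $s$ classes. So among any $s+1$ distinct such degrees, the largest
and the smallest differ by at least $d$.

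A path of length $j$ in $F$ passes through $i\geq j/2$ even elements, and their degrees strictly
decrease. Its degree is therefore at least
$$d\left\lfloor\frac{i-1}s\right\rfloor\ \geq\ \frac{d(i-s)}s\ \geq\ (j-2s)u .$$
By Lemma \ref{basic}, the first condition of Definition \ref{adapted} holds with $b=4s$.

There is a $t$ such that no even element has its degree in the open interval $(t,t+2u)$. Put $c=t+u$
and
$$G=F^{\leq c+d}/F^{\leq c}.$$
This is free of rank $2m$. It is a complex under $D$, because $D^2$ sends each basis element to $f$
times a basis element whose degree is smaller by $d$. A path in $G$ passes through at most $s$ even
elements, so it has length at most $2s$. By Lemma \ref{class}, there is an integral $W$ of dimension
$n+1-2s$ such that $G\otimes k(W)$ is not exact.

Suppose that $1=Dh+hD+g$ over $k(W)$, where $h$ raises degrees by less than $u$ and $g$ lowers
degrees. An even element of degree $\leq c$ has degree $\leq t$, so $h$ sends it into $F^{\leq c}$. An
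odd element of degree $\leq c$ is sent to a combination of even elements of degree less than $t+2u$,
hence of degree $\leq t$. Thus $h$ preserves $F^{\leq c}$, and by periodicity it preserves
$F^{\leq c+d}$. It follows that $1-g$ is homotopic to zero on $G\otimes k(W)$. But $g$ is nilpotent on
this finite-dimensional space, so $1-g$ is an automorphism. Then $G\otimes k(W)$ is exact, a
contradiction.
\end{proof}

\begin{theorem}{\bf(few residue classes)}\label{classes}
Let $X$ be a smooth hypersurface of dimension $n\geq2$ and degree $d$, over any field, and let $\sE$
be a non-split ACM bundle on $X$. Suppose that the degrees of the minimal generators of $H^0_*(\sE)$
lie in at most $s$ residue classes modulo $d$. Then the number of these generators is at least
$$n^{-4s-2}\exp\left(\frac n{10s}\right).$$
\end{theorem}
\begin{proof}
If $n<15s$ the bound is less than $1$, so assume $n\geq15s$. By Remark \ref{reduction} we may work
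with a reduced matrix factorization in positive characteristic. Apply Theorem \ref{main} to the triple
of Lemma \ref{adapted-W}. We have $\nu+1=n+2-2s\leq n$ and $L=2s(\nu+1)\leq n^2$. Also
$$\frac{(\nu-b)^2}{\nu+1}\ \geq\ (\nu+1)-2(b+1)\ =\ n-10s,$$
so that
$$n\ \geq\ K\ \geq\ \frac{2(n-10s)}{\pi^2s}\ \geq\ \frac n{5s}-2\ \geq\ 1.$$
Since $2e^4\leq n^{5/2}$ for $n\geq15$, we conclude that
$$m^2\ \geq\ \frac{e^{n/5s}}{2e^4\,n^{8s+3/2}}\ \geq\ n^{-8s-4}e^{n/5s}. \qedhere$$
\end{proof}

\begin{remark}\
\begin{enumerate}
\item In Theorem \ref{classes} the degrees of the relations are arbitrary. Since $m\leq rd$, the
theorem also bounds the rank of $\sE$, at the cost of a factor $d$.
\item Both bounds on $m$ extend to singular hypersurfaces. If $J$ has height $c\geq4$, a general
linear section of dimension $c-2$ is smooth. A reduced matrix factorization restricts to one on this
section, with the same size and the same hypotheses. So the bounds hold with $n$ replaced by $c-2$.
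\end{enumerate}
\end{remark}

The bundles which attain the conjectured bound show what the two theorems do and do not cover.

\begin{example}
Suppose that the characteristic does not divide $d$. Let $n=2l-2$ with $l\geq2$, and let
$1\leq a\leq d/2$. Write the equation of the Fermat hypersurface as
$$f=\sum_{i=1}^l(x_i^d-y_i^d)=\sum_{i=1}^lg_ih_i,\qquad\deg g_i=a .$$
The tensor product of the factorizations $(g_i,h_i)$ has size $2^{l-1}$. It defines an ACM bundle of
rank $2^{l-2}=2^{\lfloor(n-1)/2\rfloor}$. Up to a twist, the generators have degrees $i(d-2a)$ for
$0\leq i\leq l/2$.

When $d=3a$, all non-zero entries have degree at least $d/3$. The degrees of the generators lie in
three classes modulo $d$, although they range over an interval of length about $nd/12$. Both theorems
give exponential bounds for this bundle, however large $d$ is. So exponential growth is the correct
order under either hypothesis, and the base cannot be raised above $\sqrt2$.

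When $a=1$ and $d>n$, both matrices have linear entries, and the generators occupy
$\lfloor l/2\rfloor+1$ classes. Here neither theorem gives any information. For bundles of this kind,
with long paths of entries of small degree, we do not know how to prove an exponential bound.
\end{example}

\end{document}
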